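# Two-Term Weyl Asymptotics and Quantum Ergodicity for Difference Operators on Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a self-adjoint difference operator with constant coefficients on the points of $\epsilon\mathbb Z^d$, $d\ge2$, inside a bounded domain, with Dirichlet boundary condition. We prove a two-term Weyl formula for its eigenvalue counting function, with an explicit boundary term, and quantum ergodicity of its eigenvectors in energy windows of length $\epsilon$. Both results hold for every domain with smooth algebraic boundary, with no hypothesis on a classical flow. In particular the lattice Laplacian on a disc is quantum ergodic, although the Euclidean Laplacian on a disc is not. The proof combines an analysis of diffraction at the boundary with Ax's theorem on functional transcendence.

## 1. Introduction and main results

Weyl's law counts eigenvalues by phase space volume. For a Euclidean domain Weyl conjectured a second term proportional to the area of the boundary. Ivrii [Iv80] proved this under the assumption that the periodic billiard trajectories have measure zero. To our knowledge it is still open whether that assumption always holds, even for algebraic boundaries. The billiard also governs the eigenfunctions: they equidistribute if it is ergodic, and they fail to do so in the disc.

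Klein, Reiß and Rosenberger [KRR] proved the one-term law with sharp remainder $O(\epsilon^{1-d})$ for difference operators on $\epsilon\mathbb Z^d$ with smooth symbols. They leave open the finer questions of a second term, clustering and ergodicity. As their original motivation they name Markov chains on large finite sets.

We answer these questions for the basic operators on a finite set, which include the generator of a symmetric random walk killed on leaving a domain. Fourier series do not reduce this problem to the continuous theory, since the discrete boundary is rough at the scale of the wavelength and diffracts an incoming wave into countably many directions. This diffraction is also the reason why no dynamical hypothesis is needed.

Let $d\geq 2$ and $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$. For a bounded open set $\Omega\subset\mathbb R^d$ put $\Lambda=\{n\in\mathbb Z^d:\epsilon n\in\Omega\}$. For $a\in C^\infty(\mathbb R^d\times\mathbb T^d)$ define on $\ell^2(\Lambda)$
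$$\mathrm{Op}(a)u(n)=(2\pi)^{-d}\sum_{n'\in\Lambda}\int_{\mathbb T^d}e^{i(n-n')\cdot\xi}a(\epsilon n,\xi)u(n')\,d\xi .$$
Let $p(\xi)$ be a real nonconstant trigonometric polynomial. We study $P_\epsilon=\mathrm{Op}(p)$, the compression to $\ell^2(\Lambda)$ of the Fourier multiplier $p(D)$. Its eigenvalues are $\lambda_j$, and $N_\epsilon(E)=\#\{j:\lambda_j\le E\}$. We write
$$v=\nabla p,\qquad \mathcal F_E=\{p=E\},\qquad d\mu_E=\frac{d\sigma}{|v|},\qquad \mathfrak n(E)=(2\pi)^{-d}\operatorname{vol}\{p\le E\}.$$
Here $d\sigma$ always denotes surface measure. The outer unit normal of $\partial\Omega$ is $\nu$.

**Hypothesis 1.1.**

1. $\Omega$ is bounded and connected. Its boundary is a real-analytic hypersurface contained in the zero set of a nonzero polynomial.
2. The energy $E$ is *admissible*: it is a regular value of $p$, the Fermi surface $\mathcal F_E$ is nonempty, and its Gauss curvature vanishes identically on no component.

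No convexity is assumed. Each component of $\partial\Omega$ has an elliptic point, so the curvature of $\partial\Omega$ is nonzero almost everywhere. Hence $\nu(x)$ has rationally independent components for almost every $x$. The admissible energies form an open set.

For $\operatorname{Im}z>0$ let $c_m(z)$ be the Fourier coefficients of $\log(p-z)$, using the principal branch. The main results are the following.

**Theorem 1.2.** *Assume Hypothesis 1.1. Then, locally uniformly in the admissible energy $E$,*
$$N_\epsilon(E)=\epsilon^{-d}|\Omega|\,\mathfrak n(E)+\epsilon^{1-d}B(E)+o(\epsilon^{1-d})\qquad(\epsilon\downarrow0).$$
*The function $B$ is continuous on the admissible energies and is given by*
$$B(E)=-\frac1{4\pi}\lim_{\eta\downarrow0}\operatorname{Im}\sum_{m\in\mathbb Z^d}c_m(E+i\eta)\,c_{-m}(E+i\eta)\int_{\partial\Omega}|m\cdot\nu|\,d\sigma. \tag{1.1}$$

In particular there is no clustering: $[E,E+A\epsilon]$ contains $(A|\Omega|\mathfrak n'(E)+o(1))\epsilon^{1-d}$ eigenvalues for each $A>0$.

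**Theorem 1.3.** *Assume Hypothesis 1.1, and let $(u_j)$ be any orthonormal eigenbasis of $P_\epsilon$. Let $a\in C^\infty(\mathbb R^d\times\mathbb T^d)$, and let $\bar a(E)$ be its mean over $\Omega\times\mathcal F_E$ with respect to $dx\,d\mu_E$. Then for every $A>0$, locally uniformly in the admissible energy $E$,*
$$\epsilon^{d-1}\sum_{|\lambda_j-E|\le A\epsilon}\big|\langle u_j,\mathrm{Op}(a)u_j\rangle-\bar a(E)\big|^2\longrightarrow0\qquad(\epsilon\downarrow0).$$

**Corollary 1.4.** *For the lattice Laplacian, $p=\sum_j(2-2\cos\xi_j)$, both theorems hold at every $E\in(0,4d)\setminus4\mathbb Z$. Moreover, for every $f\in C(\overline\Omega)$,*
$$\frac1{|\Lambda|}\sum_j\Big|\sum_{n\in\Lambda}f(\epsilon n)|u_j(n)|^2-\frac1{|\Omega|}\int_\Omega f\,dx\Big|^2\longrightarrow0 .$$

Some curvature is necessary, since the sine basis of a cube violates Theorem 1.3. Algebraicity is used only in Proposition 4.1. The other proofs apply to any smooth boundary with almost everywhere nonzero curvature for which the conclusion of that proposition holds. We obtain no rate of convergence and no result at critical energies.

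We now comment on earlier work. The operators $P_\epsilon$ are multidimensional Toeplitz matrices. For regular functions $f$, two-term asymptotics of $\operatorname{tr}f(P_\epsilon)$ are the subject of the strong Szegő theorems of Linnik [Li75] and Doktorskii [Do84]. Widom [Wi80] and Sobolev [So17] treat the continuous counterpart. The series in (1.1) is the Szegő constant of that theory. Those results do not cover the step function, which is sensitive to the dynamics at times of order $1/\epsilon$.

For differential operators, two-term counting formulas go back to [DG75] and [Iv80]. See [SV97] for branching billiards and convex analytic domains, and [GK12] for partial results on periodic trajectories.

Quantum ergodicity originates with Shnirelman [Sh74]. It was proved for ergodic billiards in [GL93, ZZ96], and for ray splitting under an ergodicity assumption in [JSS15]. On graphs it is known for expanders with few short cycles [AL15] and for boxes in periodic graphs [MS23]. Numerical evidence of chaotic behaviour in lattice billiards appears in [UV22].

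Several ideas below are borrowed. Seeley [Se78] estimated the boundary layer by propagating away from the boundary. Zelditch [Ze96] phrased quantum ergodicity in terms of operator algebras. The dimension count in Section 6 is in the spirit of Landau's density theorems [La67].

The paper is organised as follows. Section 2 analyses the boundary layer and computes $B$. Section 3 constructs a limit of the dynamics at a fixed energy and derives the law of reflection. Section 4 shows that the resulting branching billiard has no cycles. Sections 5 and 6 prove the two theorems. Appendix A states the results we quote.

## 2. The boundary layer

Let $\varrho$ be the signed distance to $\partial\Omega$, positive in $\Omega$, and put $y(n)=\varrho(\epsilon n)/\epsilon$. Fix $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and put $\chi_R(n)=\chi(y(n)/R)$. With $\Pi_\lambda=1_{(-\infty,\lambda]}(P_\epsilon)$ define
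$$D(\phi,\lambda)=\epsilon^{d-1}\sum_{n\in\Lambda}\phi(n)\big(\Pi_\lambda(n,n)-\mathfrak n(\lambda)\big).$$
Throughout this section $I$ is a compact interval of admissible energies.

### 2.1. Half-space operators

**Lemma 2.1.** *The measures $\epsilon^{d-1}\sum_{n\in\mathbb Z^d}\delta_{(\epsilon n,y(n))}$ converge vaguely to $d\sigma\otimes dy$ on $\partial\Omega\times\mathbb R$. Moreover $|\Lambda|=\epsilon^{-d}|\Omega|+o(\epsilon^{1-d})$.*

*Proof.* Compare each lattice point with a unit cube. This shows that the measures are locally bounded, and that any limit gives $\Sigma\times[-R,R]$ the mass $(2R+O(1))|\Sigma|$ for Borel sets $\Sigma\subset\partial\Omega$.

Near the boundary $y(n+m)=y(n)-m\cdot\nu+O(\epsilon)$. So any limit is invariant under $(x,y)\mapsto(x,y-m\cdot\nu(x))$. These translations are dense in $\mathbb R$ for almost every $x$, which identifies the limit.

For the last claim write $1=\chi_R+(1-\chi_R)$. The first claim applies to $\chi_R$. By Taylor's formula on unit cubes, the sum of $1-\chi_R$ over $\Lambda$ differs from its integral by $O(\epsilon^{1-d}/R)$. Let $R\to\infty$. ∎

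For $y>0$ let $W_{\nu,y}$ be the compression of $p(D)$ to $\{m\in\mathbb Z^d:m\cdot\nu<y\}$. Let $\mu_{\nu,y}$ be its spectral measure at the site $0$, and set
$$B_R(\lambda)=\int_{\partial\Omega}\int_0^\infty\chi(y/R)\big(\mu_{\nu,y}((-\infty,\lambda])-\mathfrak n(\lambda)\big)\,dy\,d\sigma .$$

**Lemma 2.2.** *For fixed $R$ the function $B_R$ is continuous, and $D(\chi_R,\cdot)\to B_R$ uniformly.*

*Proof.* The operator $W_{\nu,y}$ has no eigenvalues, by the classical argument for Toeplitz operators. If $u$ is an eigenvector, then $g=(p(D)-\lambda)u$ is supported in the complementary half-space. The Fourier coefficients of $(p-\lambda)|\hat u|^2=\hat g\,\overline{\hat u}$ are therefore supported in an open half-space. This function is real, so it vanishes, and $u=0$.

For a polynomial $h$, the number $h(P_\epsilon)(n,n)$ depends only on which of finitely many sites $n+m$ lie in $\Lambda$. It equals $\int h\,d\mu_{\nu,y(n)}$ unless $y(n)$ is within $O(\epsilon)$ of one of finitely many numbers $m\cdot\nu$. By Lemma 2.1 the weighted sums of the local spectral measures converge weakly. The limit has no atoms, so the distribution functions converge uniformly. ∎

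### 2.2. Wave packets

**Lemma 2.3.** *There are $\kappa,\delta_0,C>0$ such that for $\lambda\in I$ and $1\le R\le R'\le\delta_0/\epsilon$,*
$$|D(\chi_{R'}-\chi_R,\lambda)|\le C\big(R^{-\kappa}+(\epsilon R')^\kappa\big).$$
*For $a\in C_c^\infty(\Omega)$ we have $D(a(\epsilon\,\cdot),\lambda)=O(1)$ uniformly on $I$.*

*Proof.* We may assume that $R$ is large. A *bump of scale $r$* is a real function $\phi$ with $|\partial^\alpha\phi|\le C_\alpha r^{-|\alpha|}$, supported in a ball of radius $r$ whose double lies in $\epsilon^{-1}\Omega$.

The function $\chi_{R'}-\chi_R$ is a sum, over dyadic $r$ between $cR$ and $R'$, of $O((\epsilon r)^{1-d})$ bumps of scale $r$ at distance $O(r)$ from the boundary. Each is a difference of squares of slightly larger bumps. So it suffices to prove, for some $\kappa'>0$,
$$|D(\phi^2,\lambda)|\le C(\epsilon r)^{d-1}\theta^{\kappa'},\qquad \theta=r^{-1/2}+(\epsilon r)^{1/2}, \tag{2.1}$$
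together with the same bound without the factor $\theta^{\kappa'}$ for arbitrary bumps.

Put $u_\xi(n)=\phi(n)e^{in\cdot\xi}$. We claim that if $T\le r^{3/2}$ and $\operatorname{supp}\phi+tv(\xi)\subset\epsilon^{-1}\Omega$ for all $t\in[0,T]$, or for all $t\in[-T,0]$, then
$$|\langle u_\xi,(e^{-itP_\epsilon}-e^{-itp(D)})u_\xi\rangle|\le C_N|t|r^{-N}\qquad(|t|\le T). \tag{2.2}$$
To see this, Taylor expand the multiplier $\exp\big(-it(p(\xi+\zeta)-p(\xi)-\zeta\cdot v(\xi))\big)$ acting on $\phi$. Since $|t|r^{-2}\le r^{-1/2}$, the function $e^{-itp(D)}u_\xi$ is $O(r^{-N})$ in $\ell^2$ outside $\operatorname{supp}\phi+tv(\xi)$. Duhamel's formula gives (2.2) for one sign of $t$, and complex conjugation gives the other.

For $A\subset\mathbb T^d$ let $\mu_A$ and $\mu_A^0$ be $(2\pi r)^{-d}$ times the integral over $\xi\in A$ of the spectral measure of $u_\xi$, for $P_\epsilon$ and $p(D)$ respectively. Then
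$$D(\phi^2,\lambda)=\epsilon^{d-1}r^d\,(\mu_{\mathbb T^d}-\mu^0_{\mathbb T^d})((-\infty,\lambda]).$$
The measure $\mu_A^0$ is the image under $p$ of $(1_A*k)\,d\xi$, where $0\le k(\zeta)\le C_Nr^d\langle r\zeta\rangle^{-N}$. Its density near $I$ is therefore bounded. Since (2.2) always holds with $T=cr$, Lemma A.1 gives the bound for arbitrary bumps.

For (2.1), let $\nu$ be the normal at the boundary point nearest to the bump, and take $A=\{|v\cdot\nu|\le C_1\theta\}$ with $C_1$ large. The analytic function $v\cdot\nu$ vanishes identically on no component of $\mathcal F_\lambda$. By compactness its order of vanishing is bounded uniformly in $\nu$ and $\lambda$. Hence
$$\mu_\lambda\{|v\cdot\nu|\le s\}\le Cs^{\kappa'}$$
for some $\kappa'\in(0,1]$. So $\mu_A^0$ has density $O(\theta^{\kappa'})$ near $I$. Lemma A.1 with $T=cr$ bounds the contribution of $A$ by $C\theta^{\kappa'}/r$.

For $\xi\notin A$, one of the vectors $\pm v(\xi)$ points inward. In that direction the distance to the boundary changes by at least $\frac12C_1\theta|t|-C\epsilon t^2$, which is nonnegative for $|t|\le r/\theta$. So (2.2) holds with $T=r/\theta$, and the contribution of the complement of $A$ is $O(\theta/r)$. ∎

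### 2.3. The boundary coefficient

**Proposition 2.4.** *As $R\to\infty$, $B_R$ converges uniformly on $I$ to the function $B$ in (1.1). For $0<\delta\le\delta_0$,*
$$\limsup_{\epsilon\downarrow0}\,\sup_{\lambda\in I}|D(\chi_{\delta/\epsilon},\lambda)-B(\lambda)|\le C\delta^\kappa. \tag{2.3}$$

*Proof.* Lemmas 2.2 and 2.3 give uniform convergence to a continuous limit $B$, and they give (2.3). It remains to identify $B$.

The measures $\mu_{\nu,y}$ and $\mu_\infty=d\mathfrak n$ have the same moments up to order $cy$. By polynomial approximation, $B_R$ converges on all of $\mathbb R$ to a compactly supported distribution. Hence $B(E)$ is the limit as $\eta\downarrow0$ of the Poisson integral of this distribution at $z=E+i\eta$. That Poisson integral is
$$-\frac1\pi\operatorname{Im}\int_{\partial\Omega}\int_0^\infty\int\log(\lambda-z)\,d(\mu_{\nu,y}-\mu_\infty)(\lambda)\,dy\,d\sigma .$$

Let $\nu$ have rationally independent components. Factor $p-z=q_-q_+$, where
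$$q_\pm=\exp\Big(\tfrac12c_0+\sum_{\pm m\cdot\nu>0}c_me^{im\cdot\xi}\Big).$$
The operators $q_+(D)^{\pm1}$ preserve the functions supported in $\{m\cdot\nu<y\}$, and $q_-(D)^{\pm1}$ preserve those supported in the complement. Therefore
$$(W_{\nu,y}-z)^{-1}=q_+(D)^{-1}\,1_{\{m\cdot\nu<y\}}\,q_-(D)^{-1}.$$
Let $a_m$ and $b_m$ be the Fourier coefficients of $q_+^{-1}$ and $q_-^{-1}$. The entry at $(0,0)$ is $\sum_{m\cdot\nu<y}a_mb_{-m}$, so
$$\int_0^\infty\!\!\int\frac{d(\mu_{\nu,y}-\mu_\infty)}{\lambda-z}\,dy=-\sum_m(m\cdot\nu)a_mb_{-m}=-\sum_{m\cdot\nu>0}(m\cdot\nu)\,c_m\,\partial_zc_{-m}.$$
The last step uses $\partial_\nu q_+^{-1}=-q_+^{-1}\partial_\nu\log q_+$.

The sum of $(m\cdot\nu)c_m\partial_zc_{-m}$ over all $m$ vanishes, because $(p-z)^{-1}\partial_\nu\log(p-z)$ has mean zero. So the right side equals $-\frac14\partial_z\sum_m|m\cdot\nu|c_mc_{-m}$. Integrating in $z$ from $i\infty$ gives (1.1). ∎

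We record two consequences, for $E_\epsilon\to E$ admissible and $A\ge1$. The sharp bound $D(1,\lambda)=O(1)$ gives
$$\#\{j:|\lambda_j-E_\epsilon|\le A\epsilon\}\le CA\epsilon^{1-d}. \tag{2.4}$$
By (2.3) and the continuity of $B$, no mass is trapped at the boundary:
$$\lim_{\delta\downarrow0}\limsup_{\epsilon\downarrow0}\ \epsilon^{d-1}\operatorname{tr}\big(\chi_{\delta/\epsilon}\,1_{[E_\epsilon-A\epsilon,E_\epsilon+A\epsilon]}(P_\epsilon)\big)=0. \tag{2.5}$$

## 3. The limit dynamics

Fix an admissible $E$, sequences $\epsilon\to0$ and $E_\epsilon\to E$, and a free ultrafilter along which all limits are taken. It suffices to prove the two theorems along every such choice. Write $\mathcal F=\mathcal F_E$ and $H_\epsilon=(P_\epsilon-E_\epsilon)/\epsilon$.

### 3.1. A trace algebra

Consider norm-bounded sequences $K=(K_\epsilon)$ of operators on $\ell^2(\Lambda)$ of rank $O(\epsilon^{1-d})$. With the inner product $\lim\epsilon^{d-1}\operatorname{tr}K_\epsilon^*K'_\epsilon$, and modulo null vectors, they form a Hilbert algebra. Its left von Neumann algebra carries a faithful normal semifinite trace $\tau$. Every norm-bounded sequence defines an element of this von Neumann algebra.

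Let $G$ be the normal element defined by $(H_\epsilon-i)^{-1}$. Let $\mathcal M$ be the corner cut out by the support of $G$, and put $\mathcal H=L^2(\mathcal M,\tau)$. Then $G=(H-i)^{-1}$ for a self-adjoint operator $H$ affiliated with $\mathcal M$, and $U(t)=e^{-itH}$ is represented by $e^{-itH_\epsilon}$. By (2.4), $G\in\mathcal H$, and
$$\tau(Kg(H))=\lim\epsilon^{d-1}\operatorname{tr}K_\epsilon\, g(H_\epsilon)$$
for bounded sequences $K$ and continuous $g=O(\langle\lambda\rangle^{-2})$.

For $a\in C_c^\infty(\Omega\times\mathbb T^d)$ the commutator $[H_\epsilon,\mathrm{Op}(a)]$ is bounded, by (A.1). So $\mathrm{Op}(a)$ commutes with the support of $G$ and defines an element of $\mathcal M$, which we also call $a$. This gives a representation of $C_0(\Omega\times\mathbb T^d)$. By (2.5) it is nondegenerate, and $\mathrm{Op}(a)$ represents $a$ also for symbols that do not vanish near $\partial\Omega$.

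Let $\varphi_t(x,\xi)=(x+tv(\xi),\xi)$. Suppose that $\varphi_t(\operatorname{supp}a)\subset\Omega\times\mathbb T^d$ for all $t$ in a compact interval containing $0$. For such $t$, (A.1) gives
$$U(t)\,a\,U(-t)=a\circ\varphi_{-t}. \tag{3.1}$$
By nonstationary phase, $e^{-itp(D)/\epsilon}\mathrm{Op}(a)$ is $O(\epsilon^\infty)$ outside $\Lambda$. Duhamel's formula then gives
$$\operatorname{tr}\mathrm{Op}(a)e^{-itH_\epsilon}=(2\pi)^{-d}\sum_n\int a(\epsilon n,\xi)\,e^{-it(p(\xi)-E_\epsilon)/\epsilon}\,d\xi+O(|t|\epsilon^\infty). \tag{3.2}$$

A *chord* $\gamma$ consists of a momentum $\xi\in\mathcal F$ and a maximal open segment in $\Omega$ parallel to $v(\xi)$ that is transversal to $\partial\Omega$ at both ends. It starts at $x^-$ and ends at $x^+=x^-+Lv(\xi)$, where $L=L(\gamma)>0$. The manifold $\Gamma$ of chords carries the finite measure
$$d\gamma=(2\pi)^{1-d}|v\cdot\nu|\,d\sigma\,d\mu_E,$$
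which may be computed at either end. The interior ball condition gives $L\ge c|v\cdot\nu|$, so $\int L^{-1}d\gamma<\infty$.

The points $(x^-+uv,\xi)$ with $0<u<L$ form an open set $X\subset\Omega\times\mathcal F$, with coordinates $(\gamma,u)$. It has full measure by Sard's theorem. For $g=O(\langle\lambda\rangle^{-2})$ with $\hat g$ supported in the above time interval, (3.2) yields
$$\tau(a\,g(H))=\frac1{2\pi}\int g\,d\lambda\int_Xa\,d\gamma\,du. \tag{3.3}$$
Taking $g>0$ shows that the representation extends to a normal representation of $L^\infty(X)$.

Left and right multiplication by $L^\infty(X)$ define a joint spectral measure on $X\times X$, with points $(\omega,\omega')$. We say that $\psi\in\mathcal H$ is *carried by* $\mathcal R\subset X\times X$ if $1_{\mathcal R}\psi=\psi$.

### 3.2. The scattering operator

**Lemma 3.1.** *There is a projection $e_0\in\mathcal M$ such that, with $\mathcal N=e_0\mathcal H$,*
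$$\mathcal H\cong\{\psi\in L^2(\mathbb R_+;\mathcal N):\psi(u)=1_{\{L>u\}}\psi(u)\}.$$
*Here $L^\infty(X)$ acts by multiplication, and $H\psi=-i\partial_u\psi$ on $\operatorname{dom}H$. Operators commuting with $L^\infty(X)$ and $U(t)$ act on the values $\psi(u)$. The algebra $\mathcal M_0=e_0\mathcal Me_0$ contains $L^\infty(\Gamma)$, and its trace $\tau_0$ satisfies $\tau_0(f)=\int f\,d\gamma$. In particular $\tau_0$ is finite.*

*Proof.* Consider a flow box $\Gamma'\times(u_1,u_2)$ in $X$. By (3.1), $U(t)$ translates the spectral measure of $u$ and commutes with that of $\gamma$, as long as one stays in the box. Translating the box along the $u$-axis extends this to a system of imprimitivity for $\mathbb R$. By the Stone–von Neumann–Mackey theorem [Ma49] it is a multiple of the regular system. These identifications agree on overlaps and give the stated description with some Hilbert space $\mathcal N$.

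Right multiplications act on the values. So the functions $L^{-1/2}1_{\{u<L\}}w$, $w\in\mathcal N$, form a closed right submodule. It has the form $e_0\mathcal H$, and we identify it with $\mathcal N$.

Let $b=f(\gamma)h(u)$ be real and supported in a flow box, and let $\hat g$ have small support. Then $b\,g(H)\,b$ acts as $f^2\otimes h\,g(D_u)h$, so
$$\tau(b\,g(H)\,b)=\frac{\tau_0(f^2)}{2\pi}\int g\,d\lambda\int h^2du. \tag{3.4}$$
Comparison with (3.3) identifies $\tau_0$ on $L^\infty(\Gamma)$. ∎

For $\psi\in\operatorname{dom}H$ write $\psi^-=\psi(0)$ and $\psi^+=\psi(L)$ for the departing and arriving values. The one-dimensional trace inequality gives
$$\|\psi^\pm\|^2\le\|L^{-1/2}\psi\|^2+2\|\psi\|\,\|H\psi\|. \tag{3.5}$$
The space $\mathcal D=\{GK:K\in\mathcal M\cap\mathcal H\}$ is a core for $H$ and is invariant under $U(t)$.

**Proposition 3.2.** *We have $L^{-1/2}G\in\mathcal H$. There is a unitary $S\in\mathcal M_0$ such that $\psi^-=S\psi^+$ for all $\psi\in\operatorname{dom}H$ with $L^{-1/2}\psi\in\mathcal H$. The vectors $\psi^+$, $\psi\in\mathcal D$, are dense in $\mathcal N$.*

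*Proof.* By (3.1) the measure $a\mapsto\tau(a\,GG^*)$ has a density that is constant along each chord. Majorise $\langle\lambda\rangle^{-2}$ by a function of integral $O(1/L)$ with Fourier support in $[-L/4,L/4]$, and apply (3.3) near the midpoint of the chord. This bounds the density by $C/L$. Hence
$$\|L^{-1/2}G\|^2\le C\int L^{-1}d\gamma<\infty .$$
By (3.5), the elements of $\mathcal D$ have boundary values in $\mathcal N$.

If $\psi_1,\psi_2\in\operatorname{dom}H$ and $L^{-1/2}\psi_i\in\mathcal H$, then integration by parts and the symmetry of $H$ give
$$\langle\psi_1^+,\psi_2^+\rangle=\langle\psi_1^-,\psi_2^-\rangle. \tag{3.6}$$
So the map $\psi^+\mapsto\psi^-$, $\psi\in\mathcal D$, extends to a partial isometry $S$. It commutes with right multiplication and thus lies in $\mathcal M_0$.

Let $e_+=S^*S$ and suppose $e_+\ne e_0$. Since $\tau_0$ is finite, the operator $e_+(e^{-L}-S^*)$ annihilates some $w\neq0$ in $\mathcal N$. Put $\Psi(u)=1_{\{u<L\}}e^{-u}w$. For $\psi\in\mathcal D$,
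$$\langle\Psi,(H+i)\psi\rangle=-i\langle(e^{-L}-S^*)w,\psi^+\rangle=0 .$$
As $\mathcal D$ is a core, $\Psi=0$, a contradiction. So $S$ is an isometry in a finite algebra, hence unitary. Now (3.6) with $\psi_1\in\mathcal D$ gives $\psi_2^-=S\psi_2^+$. ∎

### 3.3. The law of reflection

For a function $a(x,\xi)$ let $a^\pm\in L^\infty(\Gamma)$ be its values at the two ends of a chord. For $w\in\mathcal N$ we define two measures in the variables $(x,\xi,\omega')$:

- $\mu_w^+$ is the spectral measure of $w$ for $(x^+,\xi,\omega')$;
- $\mu_w^-$ is the spectral measure of $Sw$ for $(x^-,\xi,\omega')$.

Let $\Sigma\subset\partial\Omega$ be open with boundary of measure zero, and let $\alpha>0$. Define $\mathcal V(\Sigma,\alpha)$ as the space of $w\in\mathcal N$ such that
$$a^-Sw=Sa^+w \tag{3.7}$$
for all $a=f(x)e^{im\cdot\xi}$ with $f\in C_c^\infty(\Sigma)$ and either $m=0$ or $0<m\cdot\nu<\alpha$ on $\operatorname{supp}f$. It is a closed right submodule.

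**Lemma 3.3.**

1. *The projection $q$ onto $\mathcal N\ominus\mathcal V(\Sigma,\alpha)$ satisfies $\tau_0(q)\le\alpha|\Sigma|$.*
2. *Let $\Phi(x,\xi,\omega')$ be bounded and Borel, and zero for $x\notin\Sigma$. Suppose that all the functions $s\mapsto\Phi(x,\xi+s\nu(x),\omega')$ are continuous with Fourier support in $[-\alpha',\alpha']$, where $\alpha'<\alpha$. Then $\int\Phi\,d\mu_w^+=\int\Phi\,d\mu_w^-$ for $w\in\mathcal V(\Sigma,\alpha)$.*
3. *If $\Phi$ is bounded, Borel and constant along the lines $\xi+\mathbb R\nu(x)$, this identity holds for all $w\in\mathcal N$.*

*Proof.* (1) Let $Y$ be the set of sites with $-\alpha<y(n)\le0$ whose nearest boundary point lies in $\Sigma$. By Lemma 2.1, $\epsilon^{d-1}|Y|\to\alpha|\Sigma|$.

Extend $f$ to a thin tubular neighbourhood, and put $Au(n)=f(\epsilon n)u(n+m)$. For small $\epsilon$, the condition on $m$ implies that $A$ maps $\ell^2(\Lambda)$ into itself and that $1_\Lambda A1_{\Lambda^c}=1_\Lambda A1_{\Lambda^c}1_Y$. For $u\in\ell^2(\Lambda)$ with $1_Yp(D)u=0$ we therefore have
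$$H_\epsilon Au=AH_\epsilon u-i\,\mathrm{Op}(v\cdot\nabla_xa)u+O(\epsilon)\|u\|. \tag{3.8}$$

The condition $1_Yp(D)(H_\epsilon-i)^{-1}u=0$ has codimension at most $|Y|$ and does not depend on $a$. Let $r$ be the support of the compression to $\mathcal M$ of the projections onto the orthogonal complements of these subspaces. Then $\tau(r)\le\alpha|\Sigma|$.

If $K\in\mathcal M\cap\mathcal H$ and $rK=0$, then (3.8) shows that $aGK\in\operatorname{dom}H$. By Proposition 3.2, $(GK)^+$ satisfies (3.7). For arbitrary $K\in\mathcal M\cap\mathcal H$ it follows that
$$q(GK)^+=q(Gr)^+K .$$
These vectors are dense in $q\mathcal N$. So $q(Gr)^+$ has left support $q$ and right support at most $r$, and $\tau(q)\le\tau(r)$.

(2) By (3.7) and complex conjugation, $\mu_w^+-\mu_w^-$ annihilates $f(x)e^{im\cdot\xi}h(\omega')$ for all bounded Borel $f,h$ with $f=0$ outside $\Sigma\cap\{|m\cdot\nu|<\alpha\}$. Here we use that $\{m\cdot\nu=0\}$ is a null set for $m\ne0$.

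Choose a Schwartz function $k$ with $\hat k=1$ on $[-\alpha',\alpha']$ and $\operatorname{supp}\hat k\subset(-\alpha,\alpha)$. Convolution with $k$ along the lines multiplies the $m$-th Fourier mode by $\hat k(m\cdot\nu)$. So the convolution of $\mu_w^+-\mu_w^-$ with $k$ vanishes over $\Sigma$. Since this convolution leaves $\Phi$ unchanged, the claim follows.

(3) Take $\Sigma=\partial\Omega$ and let $\alpha\downarrow0$. By (1), $q\to0$ strongly. ∎

Part (3) says that a wave arriving at $x$ with momentum $\xi$ departs from $x$ with momenta in $\xi+\mathbb R\nu(x)$. This line winds around the torus and meets $\mathcal F$ infinitely often.

We encode this in a directed graph $\mathfrak G$. Its vertices are the pairs $(x,\xi+\mathbb R\nu(x))$ with $x\in\partial\Omega$. Its edges are the chords, each running from the vertex at $x^-$ to the vertex at $x^+$. Each vertex has countably many edges. A *branching trajectory* is a directed walk in $\mathfrak G$, with $u$ increasing at unit speed.

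For a Borel set $\mathcal R\subset X\times X$ let $\mathcal R_t$ consist of the pairs $(\omega_t,\omega')$ such that a branching trajectory leads in time $t$ from some $\omega$ with $(\omega,\omega')\in\mathcal R$ to $\omega_t$. For $t<0$ the trajectories are followed backwards. The steps of a trajectory are given by countably many local diffeomorphisms, so $\mathcal R_t$ is Borel.

**Proposition 3.4.** *If $\psi\in\mathcal H$ is carried by $\mathcal R$, then $U(t)\psi$ is carried by $\mathcal R_t$.*

*Proof.* Let $t>0$; the other case is symmetric. We show that $\|1_{\mathcal R_t}U(t)\psi\|\ge\|1_{\mathcal R}\psi\|$. By density we may assume $\psi\in\mathcal D$.

Then $\psi_s=U(s)\psi$ solves $(\partial_s+\partial_u)\psi_s=0$, and its boundary values are bounded uniformly in $s$ by (3.5). For a bounded function $h$ of $(s-u,\gamma,\omega')$, integration by parts gives
$$\langle\psi_t,h\psi_t\rangle-\langle\psi_0,h\psi_0\rangle=\int_0^t\big(\langle\psi_s^-,h\psi_s^-\rangle-\langle\psi_s^+,h\psi_s^+\rangle\big)\,ds .$$
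This holds first for smooth $h$, and then for Borel $h$ because all terms are finite measures.

Let $h$ be the indicator of those passages along chords that occur in trajectories issuing from $\mathcal R$ at time $0$. If an arrival at time $s>0$ has $h=1$, then so does every departure from the same vertex at time $s$. Apply Lemma 3.3(3) to the indicator of these vertices. It shows that the integrand is nonnegative. ∎

## 4. Absence of cycles

The law of reflection is linear in $\xi$, whereas the velocity is algebraic in $e^{i\xi}$. This prevents walks from closing up.

**Proposition 4.1.** *For almost every chord, the connected component of $\mathfrak G$ that contains it is a tree, directions being ignored.*

*Proof.* If the component contains a cycle, then some walk starts with the given chord, never uses an edge twice in succession, and uses some edge twice. By transversality such walks come in countably many analytic families.

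Suppose this happens on a set of positive measure. Then there is a connected open set in $\Gamma$, of dimension $2d-2$, with analytic functions $x_j\in\partial\Omega$, $\xi_j\in\mathbb R^d$, $t_j\ne0$ and $s_j\ne0$ such that
$$p(\xi_j)=E,\qquad x_j-x_{j-1}=t_jv(\xi_j),\qquad \xi_{j+1}-\xi_j=s_j\nu_j,\qquad \nu_j=\nu(x_j),$$
and such that $\xi_i-\xi_l$ is constant for some $i\ne l$. Each of $(x_{j-1},\xi_j)$ and $(x_j,\xi_j)$ is a local diffeomorphism into $\partial\Omega\times\mathcal F$.

Let $r_k$ be the dimension over $\mathbb Q$ of the span of the components of $\xi_1,\dots,\xi_k$ modulo constants. We shall show that $r_k=dk$ for all $k$, which is a contradiction.

Let $z_j=(e^{i\xi_{j,1}},\dots,e^{i\xi_{j,d}})$. Let $\mathcal K_k$ be the algebraic closure of $\mathbb C(x_0,z_1,\dots,z_k)$. Since $\partial\Omega$ is algebraic and the chords are transversal, $\mathcal K_k$ contains $x_j$ and $\nu_j$ for $j\le k$. Let $\mathcal L_k$ be the algebraic closure of $\mathcal K_k(\xi_1,s_1,\dots,s_{k-1})$. It contains $\xi_1,\dots,\xi_k$. Counting generators gives
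$$\operatorname{trdeg}\mathcal K_k\le(k+1)(d-1),\qquad \operatorname{trdeg}(\mathcal L_k/\mathcal K_k)\le d+k-1. \tag{4.1}$$
These bounds add up to $dk+2d-2$. On the other hand, Theorem A.3 gives
$$\operatorname{trdeg}\mathcal L_k\ge r_k+2d-2. \tag{4.2}$$
So if $r_k=dk$, both bounds in (4.1) are equalities. In that case:

- (a) $z_k$ is not algebraic over $\mathcal K_{k-1}$;
- (b) the components of $\xi_1$ and $s_1,\dots,s_{k-1}$ are algebraically independent over $\mathcal K_k$.

We have $r_1=d$ because $\mathcal F$ contains no flat piece. Assume $r_k=dk$ and $r_{k+1}=d(k+1)-h$ with $1\le h\le d$. Then there are $h$ independent vectors $a\in\mathbb Z^d$ for which $a\cdot\xi_{k+1}$ is a constant plus a rational combination of the components of $\xi_1,\dots,\xi_k$. For these vectors
$$a\cdot\xi_{k+1}\in\mathcal L_k,\qquad z_{k+1}^a\in\mathcal K_k .$$
Since $\partial\Omega$ is curved, $a\cdot\nu_k\not\equiv0$, and hence $s_k\in\mathcal L_k$. So $\mathcal L_{k+1}$ is algebraic over $\mathcal L_k(z_{k+1})$. By (4.2),
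$$\operatorname{trdeg}(\mathcal L_k(z_{k+1})/\mathcal L_k)\ge d-h. \tag{4.3}$$

*The case $h<d$.* The point $z_{k+1}$ satisfies $h$ monomial equations over $\mathcal L_k$, together with $p=E$. The logarithmic Jacobian of these equations has as rows the vectors $a$ and a multiple of $v(\xi_{k+1})$. Since $\mathcal F$ is curved, $v(\xi_{k+1})$ lies in no fixed proper subspace, so the rank is $h+1$. The transcendence degree is then at most $d-h-1$, contradicting (4.3).

*The case $h=d$.* Now $\xi_{k+1}$ is an affine function of $\xi_1,\dots,\xi_k$. So there are a constant vector $c$ and constant matrices $C_j$ with
$$s_k\nu_k=c+C_0\xi_1+\sum_{j=1}^{k-1}s_jC_j\nu_j .$$
Take the exterior product with $\nu_k$ and use (b). Then $c$, the columns of $C_0$ and all the vectors $C_j\nu_j$ are parallel to $\nu_k$. The direction of $\nu_k$ is not constant, so $c=0$ and $C_0=0$.

Suppose that $C_j\nu_j\not\equiv0$ for some $j<k$. Then $\nu_k$ is algebraic over $\mathcal K_{k-1}$. The Gauss map of $\partial\Omega$ has generic rank $d-1$, so $x_k$ is algebraic over $\mathcal K_{k-1}$. Hence so is the direction of $v(\xi_k)$, which is that of $x_k-x_{k-1}$. The Gauss map of $\mathcal F$ also has generic rank $d-1$, so $z_k$ is algebraic over $\mathcal K_{k-1}$. This contradicts (a).

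All terms on the right therefore vanish, and $s_k=0$. This contradiction completes the induction. ∎

## 5. Proof of Theorem 1.2

We first show that the density of states is constant at the scale $\epsilon$. The lemma includes a weight for use in Section 6.

**Lemma 5.1.** *Let $Z\in\mathcal M$ commute with $L^\infty(X)$ and with all $U(t)$. Define $\zeta\in L^\infty(\Gamma)$ by $\tau_0(Ze_0f)=\int\zeta f\,d\gamma$. Then for $a\in L^\infty(X)$ and continuous $g=O(\langle\lambda\rangle^{-2})$,*
$$\tau(Za\,g(H))=\frac1{2\pi}\int g\,d\lambda\int_X\zeta\,a\,d\gamma\,du .$$

*Proof.* By linearity and normality we may assume $Z\ge0$ and $a=b^2$, where $b=f(\gamma)h(u)$ is real, smooth and supported in a flow box. Then $\mathfrak m(g)=\tau(Zb\,g(H)\,b)$ is a positive tempered measure. The computation (3.4) proves the formula when $\hat g$ is supported near $0$. It remains to show that $\hat{\mathfrak m}$ vanishes away from $0$.

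Let $t\ne0$. Let $g_1,g_2$ be Schwartz functions with Fourier support in $(-\delta,\delta)$, where $\delta<|t|/2$ is small. By (3.1), $g_i(H)b$ is carried by the pairs $(\varphi_s\omega',\omega')$, $|s|\le\delta$, that lie on one chord. The same holds for $Zg_1(H)b$.

By Proposition 3.4, $U(t)g_2(H)b$ is carried by pairs joined by a branching trajectory of duration within $\delta$ of $t$. A pair in both sets produces a closed directed walk in $\mathfrak G$. By Proposition 4.1 this happens only for a null set of $\omega'$. The two vectors are therefore orthogonal:
$$\mathfrak m(\bar g_1g_2e^{-it\lambda})=0 .$$
Letting $g_1\to1$ shows that $\hat{\mathfrak m}$ vanishes near $t$. ∎

*Proof of Theorem 1.2.* Fix a small $\delta>0$, and put $a=1-\chi(\varrho/\delta)\in C_c^\infty(\Omega)$. Then
$$\epsilon^{d-1}\big(N_\epsilon(E_\epsilon)-|\Lambda|\mathfrak n(E_\epsilon)\big)=D(\chi_{\delta/\epsilon},E_\epsilon)+D(a(\epsilon\,\cdot),E_\epsilon).$$
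By (2.3), the first term has limit $B(E)+O(\delta^\kappa)$. We show that the second tends to zero.

Write $1_{(-\infty,0]}=g_0+g_1$, where $g_0$ is the convolution of the step function with a Schwartz function of integral one and small Fourier support. Then $g_1$ decays rapidly and is continuous except at $0$.

By (3.2), $\operatorname{tr}a\,g_0(H_\epsilon)$ differs by $O(\epsilon^\infty)$ from the corresponding trace for $p(D)$.

By Lemma 5.1 with $Z=1$, the spectral measures of $H_\epsilon$, weighted by $\epsilon^{d-1}a$, converge to Lebesgue measure multiplied by $(2\pi)^{-d}\int a\,dx\,d\mu_E$. The corresponding measures for $p(D)$ have the same limit. This limit has no atom at $0$, and the tails are controlled by (2.4). So the two contributions of $g_1$ also have the same limit.

Thus $D(a(\epsilon\,\cdot),E_\epsilon)\to0$. Let $\delta\downarrow0$ and use Lemma 2.1. Since $E_\epsilon\to E$ was arbitrary, the convergence is locally uniform. ∎

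## 6. Proof of Theorem 1.3

We may assume that $a$ is real and $\bar a(E)=0$. Conjugation by $U(t)$ is a strongly continuous unitary group on $\mathcal H$. Apply the mean ergodic theorem to $a\,g(H)$ for $g\in C_c(\mathbb R)$. It shows that the strong limits
$$Z=\lim_{t\to\pm\infty}\frac1t\int_0^tU(-s)\,a\,U(s)\,ds\in\mathcal M$$
exist and coincide. The operator $Z$ is self-adjoint and commutes with $U(t)$.

**Lemma 6.1.** *$Z$ commutes with $L^\infty(X)$.*

*Proof.* Let $A\subset X$ be Borel and $b\in C_c^\infty(X)$. Let $g$ be a Schwartz function with sufficiently small Fourier support. Then $\psi=1_Ag(H)b$ is carried by the set $\mathcal R$ of pairs $(\omega,\omega')$ on a common chord with $\omega\in A$.

Removing the chord of $\omega'$ splits its tree into two branches. Let $\mathcal C^+$ and $\mathcal C^-$ be the sets of pairs for which $\omega$ lies in the branch at the end of that chord and at its start, respectively. By Proposition 4.1 the sets $\mathcal R$, $\mathcal C^+$ and $\mathcal C^-$ are disjoint up to null sets.

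Follow a trajectory forwards for a time $s>0$, and then follow some trajectory backwards for the same time. In a tree, either the walk retraces itself and returns to its starting point, or it finishes in the branch at the end of its first chord. By Proposition 3.4, $U(-s)aU(s)\psi$ is thus carried by $\mathcal R\cup\mathcal C^+$ for $s>0$. Likewise it is carried by $\mathcal R\cup\mathcal C^-$ for $s<0$.

Hence $Z\psi$ is carried by $\mathcal R$, so $(1-1_A)Z1_Ag(H)b=0$. Let $g\to1$ and then $b\to1$. ∎

By Lemma 3.1, $Z$ acts on $\mathcal N$ and commutes with $L^\infty(\Gamma)$. It preserves $\mathcal D$, so it also commutes with $S$. The next lemma is the source of ergodicity.

**Lemma 6.2.** *Let $e\in\mathcal M_0$ be a projection commuting with $S$ and $L^\infty(\Gamma)$. Define $\zeta$ by $\tau_0(ef)=\int\zeta f\,d\gamma$. Then $\zeta$ is constant almost everywhere.*

*Proof.* For $x\in\partial\Omega$ let $d\mathfrak f_x=(2\pi)^{1-d}|v\cdot\nu(x)|\,d\mu_E$, so that $d\gamma=d\mathfrak f_x\,d\sigma$.

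*Step 1: a uniqueness statement.* Let $A\subset\mathcal F$ be compact, with $v\cdot\nu(x)>0$ on $A$ and $\mathfrak f_x(A)<\alpha'<\alpha$ for all $x\in\Sigma$. We claim that if $w\in\mathcal V(\Sigma,\alpha)$ is carried by arrivals in $\Sigma\times A$, then $w=0$.

For almost every $x$ the linear flow in the direction $\nu(x)$ is uniquely ergodic on $\mathbb T^d$, and it is transversal to $A$. For such $x\in\Sigma$ and every $\xi$, the set
$$\mathcal Z=\{s\in\mathbb R:\xi+s\nu(x)\in A\}$$
is separated and has upper uniform density at most $\mathfrak f_x(A)/2\pi<\alpha'/2\pi$.

Let $\Phi(x,\xi)$ be the squared distance in $L^2(0,\alpha')$ from the constant function $1$ to the closed span of the functions $e^{isy}$, $s\in\mathcal Z$. Put $\Phi=0$ for all other $x$. This function is bounded and Borel, and it vanishes for $\xi\in A$. For the $x$ under consideration and $\xi\notin A$ it is positive, by Theorem A.2 applied to $\mathcal Z\cup\{0\}$.

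If $(g_i)$ is an orthonormal basis of the orthogonal complement of the span, then
$$\Phi(x,\xi+t\nu)=\sum_i|\langle g_i,e^{ity}\rangle|^2 .$$
As a function of $t$ this has Fourier support in $[-\alpha',\alpha']$. By Lemma 3.3(2),
$$\int\Phi\,d\mu^-_w=\int\Phi\,d\mu_w^+=0 .$$
Departing momenta do not lie in $A$, so $\mu_w^-$ has no mass over $\Sigma$. By Lemma 3.3(3) neither has $\mu_w^+$. Hence $w=0$.

*Step 2: a dimension count.* Let $A_1,A_2$ be two sets as in Step 1, and consider the projection
$$r=e\,1^+_{\Sigma\times A_1}+(e_0-e)\,1^+_{\Sigma\times A_2}.$$
The space $\mathcal V(\Sigma,\alpha)$ is invariant under $e$. If $w\in r\mathcal N\cap\mathcal V(\Sigma,\alpha)$, then Step 1 applies to $ew$ and to $w-ew$, so $w=0$. By Lemma 3.3(1) this forces $\tau_0(r)\le\alpha|\Sigma|$.

Let $A_1,A_2$ range over the finite unions of sets from a countable base of compact neighbourhoods. Shrink $\Sigma$ to a Lebesgue point $x$, and let $\alpha$ decrease. For almost every $x$ we obtain
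$$\int_{A_1}\zeta\,d\mathfrak f_x+\int_{A_2}(1-\zeta)\,d\mathfrak f_x\le\max\big(\mathfrak f_x(A_1),\mathfrak f_x(A_2)\big).$$
By approximation this holds for all measurable sets of arriving momenta. For sets of equal measure it says
$$\int_{A_1}\zeta\,d\mathfrak f_x\le\int_{A_2}\zeta\,d\mathfrak f_x .$$
So $\zeta$ does not depend on the arriving momentum, and $\zeta(\gamma)=\zeta^+(x^+)$ almost everywhere. Exchanging arrivals and departures gives $\zeta(\gamma)=\zeta^-(x^-)$.

For functions $f(x)$ we have $Sf^+S^*=f^-$ by Lemma 3.3(3). Therefore $\tau_0(ef^+)=\tau_0(ef^-)$ and $\tau_0(f^+)=\tau_0(f^-)$. The total flux at each boundary point is positive, since $v\cdot\nu$ has mean zero on $\mathcal F$ and does not vanish identically. It follows that $\zeta^+=\zeta^-$.

*Step 3: connectivity.* By Sard's theorem every $x\in\partial\Omega$ is the end of a chord at whose momentum $\mathcal F$ has nonzero curvature. Near that chord, $(x^-,x^+)$ are coordinates on $\Gamma$. Since $\zeta^+(x^+)=\zeta^-(x^-)$, the function $\zeta^+$ is essentially constant near $x$. So it is constant on each component of $\partial\Omega$, and it takes the same value at the two ends of any chord.

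Fix $\xi\in\mathcal F$. On an inner boundary component, start near the maximum of $x\cdot v(\xi)$. A chord with momentum $\xi$ leads from there to a component on which this maximum is larger. Thus every component is linked to the outer one, and $\zeta$ is constant. ∎

*Proof of Theorem 1.3.* Apply Lemma 6.2 to the spectral projections of $Ze_0$. It shows that the function $\zeta$ associated with $Z$ in Lemma 5.1 is constant.

Choose a real $g\in C_c(\mathbb R)$ equal to $1$ on $[-A,A]$. The vector $Zg(H)$ is the orthogonal projection of $a\,g(H)$ onto the invariant vectors. By Lemma 5.1,
$$\|Zg(H)\|^2=\tau\big(Za\,g(H)^2\big)=\frac{\zeta}{2\pi}\int g^2\,d\lambda\int_Xa\,d\gamma\,du=0 .$$
So there are finite convex combinations $K$ of the operators $U(-s)aU(s)$ for which $\|Kg(H)\|$ is arbitrarily small.

The corresponding combinations $K_\epsilon$ of $e^{isH_\epsilon}\mathrm{Op}(a)e^{-isH_\epsilon}$ have the same diagonal entries in the eigenbasis as $\mathrm{Op}(a)$. Hence
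$$\lim\epsilon^{d-1}\sum_{|\lambda_j-E_\epsilon|\le A\epsilon}|\langle u_j,\mathrm{Op}(a)u_j\rangle|^2\le\|Kg(H)\|^2,$$
and the limit is zero. Together with (2.4) and the continuity of $\bar a$, this proves the theorem. ∎

*Proof of Corollary 1.4.* The critical values of $p$ lie in $4\mathbb Z$. Put $c_j=\cos\xi_j$. Up to a nonvanishing factor, the curvature of $\mathcal F_E$ is
$$\sum_j(1-c_j^2)\prod_{l\ne j}c_l=\Big(\prod_lc_l\Big)\sum_j\big(c_j^{-1}-c_j\big).$$
This vanishes on no open part of the hyperplane $\sum c_j=d-E/2$, unless $d=2$ and $E=4$. So every $E\in(0,4d)\setminus4\mathbb Z$ is admissible.

For smooth $f$, cover a compact set of admissible energies by $O(1/\epsilon)$ windows and apply Theorem 1.3. By Theorem 1.2 the remaining eigenvalues form an arbitrarily small proportion. Continuous $f$ follows by uniform approximation. ∎

## Appendix A. Quoted results

**Symbolic calculus.** For $a,b\in C_c^\infty(\Omega\times\mathbb T^d)$ we have, in operator norm,
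$$\begin{gathered}\mathrm{Op}(a)\mathrm{Op}(b)=\mathrm{Op}(ab)+O(\epsilon),\qquad \mathrm{Op}(a)^*=\mathrm{Op}(\overline{a})+O(\epsilon),\\ i\epsilon^{-1}[P_\epsilon,\mathrm{Op}(a)]=\mathrm{Op}(v\cdot\nabla_xa)+O(\epsilon).\end{gathered} \tag{A.1}$$
The operators $\mathrm{Op}(a)$ are bounded uniformly in $\epsilon$. See [KRR, Appendix A], where the sign of $\xi$ is opposite to ours.

**Traces.** We use the following facts about a von Neumann algebra with a faithful normal semifinite trace [Di81].

- The closed right submodules of $L^2(\mathcal M,\tau)$ are the ranges of the projections in $\mathcal M$.
- The left and right supports of an element of $\mathcal M$ or $L^2(\mathcal M,\tau)$ have equal trace.
- If $r,q$ are projections with $\tau(r)>\tau(q)$, then the range of $r$ meets the kernel of $q$ nontrivially.

**Lemma A.1.** *Let $\mu,\mu^0$ be positive measures of bounded mass. Suppose that $\mu^0$ has density at most $M$ on a fixed neighbourhood of a compact interval $I$, and that $|\hat\mu(t)-\hat\mu^0(t)|\le\delta|t|$ for $|t|\le T$. Then*
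$$|(\mu-\mu^0)((-\infty,\lambda])|\le C\big(M/T+T^{-2}+\delta T\big)\qquad(\lambda\in I).$$

*Proof.* Beurling's functions [Va85] give $f_-\le1_{(-\infty,0]}\le f_+$ with Fourier support in $[-1,1]$, with $f'_\pm\in L^1$, and with $f_+-f_-\le C\langle x\rangle^{-2}$. The integrals of $f_\pm(T(x-\lambda))$ against $\mu-\mu^0$ are $O(\delta T)$. The integral of their difference against $\mu^0$ is $O(M/T+T^{-2})$. ∎

**Theorem A.2** (Beurling, Kahane; see [Ka62]). *If $\mathcal Z\subset\mathbb R$ is separated and has upper uniform density less than $\alpha/2\pi$, then $(e^{isy})_{s\in\mathcal Z}$ is a Riesz sequence in $L^2(0,\alpha)$.*

**Theorem A.3** (Ax [Ax71]). *Let $y_1,\dots,y_n$ be analytic functions on a connected open subset of $\mathbb R^N$ whose span over $\mathbb Q$ has dimension $r$ modulo constants. Then*
$$\operatorname{trdeg}_{\mathbb C}\mathbb C(y_1,\dots,y_n,e^{y_1},\dots,e^{y_n})\ge r+\operatorname{rank}(\partial y).$$

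If further analytic functions raise the Jacobian rank to $N$, then adjoining them raises the transcendence degree by at least $N-\operatorname{rank}(\partial y)$. The resulting lower bound $r+N$ is the form used in (4.2).
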